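\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\bbP}{\mathbb{P}}\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\sfA}{\mathsf{A}}\newcommand{\sfX}{\mathsf{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cc}{cc}\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\SSu}{SS}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem*{corollaryintro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{assumption}[lemma]{Assumption}
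\theoremstyle{definition}
\newtheorem*{definitionintro}{Definition}

\begin{document}

\title[Big Tannaka groups in any characteristic]{Big Tannaka groups of perverse sheaves on abelian varieties in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for a simple perverse sheaf on a $g$-dimensional abelian variety to have a big Tannaka group. Suppose its support has codimension at least two and is not a sum of subvarieties. Then the group is big if the support has dimension less than $(g-1)/2$, or if its Gauss degree exceeds a constant depending only on $g$. The criterion applies to nondivisible sheaves with finite Gauss map in any characteristic, and to all nondivisible sheaves on simple abelian varieties in characteristic zero. The support may be singular and the sheaf may have any rank.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
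\tableofcontents

\section{Introduction}

Kr\"amer and Weissauer \cite{KW} attach a reductive group to every simple perverse sheaf on an abelian variety. Lawrence and Sawin \cite{LS} discovered that this Tannaka group controls the monodromy of arbitrary families, and computed it for smooth hypersurfaces. Javanpeykar, Kr\"amer, Lehn and Maculan \cite{JKLM} showed that it is big for most smooth subvarieties of less than half the ambient dimension. Their criterion was sharpened with Hodge modules in \cite{KLM}, extended to unramified morphisms in \cite{KM25}, and applied to the Shafarevich conjecture in \cite{KM23,KM25}. These criteria concern constant sheaves on smooth varieties in characteristic zero, where the relevant representation is minuscule. Over finite fields the same groups govern the distribution of character sums, by Forey, Fres\'an and Kowalski \cite{FFK}. There the main tool for computing them is Larsen's alternative, applied for instance to supports that are Sidon sets.

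\medskip

We prove a criterion that needs neither smoothness, nor constant coefficients, nor characteristic zero, and that reaches every codimension $\ge 2$. The representations that we have to consider are arbitrary, and no Hodge theory is available. We use intersection theory on the Galois closure of the Gauss map instead.

\subsection{Big Tannaka groups}

Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field $k$. Let $P$ be a simple perverse $\overline{\bbQ}_\ell$-sheaf on $A$, with $\ell$ invertible in $k$. Its singular support $\SSu(P)$ is a cone in $T^*A=A\times(\Lie A)^\vee$. Projectivizing gives a closed subset of $A\times\bbP_A$, where $\bbP_A\simeq\bbP^{g-1}$ is the space of cotangent directions. The projection of this subset to $\bbP_A$ is the \emph{Gauss map} of $P$. Throughout we make the following

\begin{assumption}\label{ass}
One of the following holds:
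\begin{enumerate}
\item[(a)] the Gauss map of $P$ is finite;
\item[(b)] $k$ has characteristic zero and $A$ is simple.
\end{enumerate}
\end{assumption}

For a local system on a smooth subvariety, (a) says that the normal bundle is ample. The convolution powers of $P$ generate a Tannaka category $\langle P\rangle$; see section~\ref{sec:conv}. We write $G\subset\GL(V)$ for its group, where $\dim V=\chi(A,P)$, and put $G^*=[G^\circ,G^\circ]$.

\begin{definitionintro}
The group $G$ is \emph{big} if $G^*$ is $\SL(V)$, $\SO(V)$ or $\Sp(V)$. The sheaf $P$ is \emph{nondivisible} if it is not isomorphic to its translate by any nonzero point. A subvariety $X\subset A$ is a \emph{sum} if $X=Z+Z'$ for subvarieties $Z,Z'$ of positive dimension. The \emph{reduced Gauss degree} of $X$ is the separable degree over $\bbP_A$ of its projective conormal variety, divided by the order of its stabilizer in $A(k)$.
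\end{definitionintro}

\begin{maintheorem}
There is an integer $N(g)$, depending only on $g$, with the following property. Suppose that $P$ is nondivisible and that its support $X$ has dimension $0<d\le g-2$ and is not a sum. Then $G$ is big in each of the following cases:
\begin{enumerate}
\item $d<(g-1)/2$;
\item the reduced Gauss degree of $X$ is at least $N(g)$.
\end{enumerate}
\end{maintheorem}

Sums have to be excluded, as products and symmetric powers of curves show. The theorem applies in the following concrete situations.

\begin{corollaryintro}
Suppose that $P$ is nondivisible and that its support $X$ has positive dimension and is not a sum. Then $G$ is big in each of the following cases:
\begin{enumerate}
\item $P$ is a shifted local system of any rank on a smooth $X$ with ample normal bundle, and $d<(g-1)/2$;
\item $g\ge4$, and $X$ is a curve on whose smooth locus no nonzero invariant $1$-form vanishes identically;
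\item $A$ is simple of characteristic zero, $d\le g-2$, and the reduced Gauss degree of $X$ is at least $N(g)$.
\end{enumerate}
\end{corollaryintro}

In (2) the sheaf may have arbitrary wild ramification, since the only other possible components of $\SSu(P)$ besides the conormal variety are cotangent fibers. For constant sheaves in characteristic zero, the main theorem combines with \cite[th.~4.10]{JKLM} to give big monodromy for families beyond the range $d<(g-1)/2$.

The main theorem is not a complete classification. It says nothing about divisors, about reduced Gauss degrees below $N(g)$ when $d\ge(g-1)/2$, or about sheaves outside assumption~\ref{ass}.

For the rest of the introduction, $P$ is nondivisible and $0<d\le g-2$.

\subsection{Simplicity}

Over $\bbC$, Kr\"amer \cite{Kr21,Kr22} relates the weights of $G$ to the points of a general fiber of the Gauss map, and relates convolution to the Pontryagin product of Segre classes. In section~\ref{sec:weights} we establish this dictionary in all characteristics, using Saito's characteristic cycles and the Manin--Mumford theorem for tori. Every weight then determines a subvariety of $A$, and proper sums of these subvarieties come from sums of conjugate weights. A first consequence is:

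\begin{theoremintro}\label{A}
If $G^*$ is not simple, then $X$ is a sum.
\end{theoremintro}

\subsection{Exceptional groups and spin representations}

An irreducible representation of a simple group of classical type is a \emph{tensor representation} if its highest weight has integer coordinates in the usual basis $\eps_1,\dots,\eps_n$. Here we regard $B_2$ as $C_2$ and $D_3$ as $A_3$, and in type $D_4$ we allow triality.

\begin{theoremintro}\label{B}
Suppose that $d<(g-1)/2$ and that $G^*$ is simple. Then $G^*$ is of classical type and $V$ is a tensor representation.
\end{theoremintro}

The bound is sharp: the Fano surface of a cubic threefold has $d=(g-1)/2$ and group $E_6$ \cite{Kr16}. Theorem~\ref{B} also shows that the numerical assumption~1.1 of \cite{JKLM} is superfluous. The idea of the proof is that in the excluded cases the weights form so many parallelograms that two points of a Gauss fiber essentially determine all the others.

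\subsection{Tensor representations}

The next step builds on an idea from \cite[lemma~7.11]{JKLM}, where a wedge power is convolved with its dual.

\begin{theoremintro}\label{C}
Suppose that $d<(g-1)/2$, that $G^*$ is simple of classical type, and that $V$ is a tensor representation other than the standard one and its dual. Then $X$ is a sum.
\end{theoremintro}

\subsection{Large Gauss degree}

When $d\ge(g-1)/2$, the sums in the previous arguments can fill up $A$ and dimension counts break down. We then average intersection numbers over the Weyl group. The argument follows the classical comparison of moments for sampling with and without replacement, and the Khovanskii--Teissier inequalities bound the error terms.

\begin{theoremintro}\label{D}
Suppose that $G^*$ is simple, that $X$ is not a sum, and that the reduced Gauss degree of $X$ is large in terms of $g$. Then $G$ is big.
\end{theoremintro}

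Case (1) of the main theorem follows from theorems \ref{A}, \ref{B} and \ref{C}, and case (2) from theorems \ref{A} and \ref{D}.

\subsection{Conventions and notation}

Subvarieties are closed and integral. A subvariety $Z\subset A$ \emph{generates} $A$ if $Z-Z$ does. A connected group is \emph{simple} if its Lie algebra is. Let $F$ be the function field of $\bbP_A$ and $\bar F$ an algebraic closure. For $y\in A(\bar F)$, let $Z_y\subset A$ be the closure of its image. The quotient
\[
\sfA:=A(\bar F)/A(k)
\]
is a $\bbQ$-vector space with an action of $\Aut(\bar F/F)$, which we call the Galois action. It has no nonzero invariants, because $A(F)=A(k)$. For $y\in\sfA$ the subvariety $Z_y$ is defined up to translation, and inclusions and equalities between such subvarieties are meant up to translation.

\section{Perverse sheaves and Gauss fibers}

In this section we attach a zero-cycle to each object of $\langle P\rangle$ and reduce to connected Tannaka groups. From now on $P$ is nondivisible and $0<d\le g-2$.

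\subsection{Characteristic cycles}

We use the following results of Beilinson and Saito for a constructible complex $K$ on a smooth projective variety $Y$. For $\ell$-adic coefficients see \cite[\S5]{UYZ}.
\begin{enumerate}
\item[(S1)] The cone $\SSu(K)\subset T^*Y$ has pure dimension $\dim Y$ and is the union of the singular supports of the simple perverse constituents of $K$. It lies in the zero section exactly over the locus where $K$ is lisse. For a nonzero local system on a smooth subvariety it is the conormal bundle \cite{Bei}.
\item[(S2)] The cycle $\CC(K)$ is additive in $K$. For perverse $K$ it is effective with support $\SSu(K)$. It computes the total dimension of vanishing cycles at isolated characteristic points, and its intersection number with the zero section is $\chi(Y,K)$ \cite{Sa17a}.
\item[(S3)] Both $\SSu$ and $\CC$ commute with external products \cite{Sa17b}.
\item[(S4)] For a morphism $f\colon Y\to Y'$ of smooth projective varieties, $\SSu(Rf_*K)$ lies in the direct image $f_\circ\SSu(K)$. If the latter has dimension at most $\dim Y'$, then $\CC(Rf_*K)=f_*\CC(K)$ \cite[th.~2.2.5]{Sa21}.
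\end{enumerate}
For a perverse sheaf $Q$ on $A$, let $\cc(Q)\in\bbZ[A(\bar F)]$ be the fiber of the projectivization of $\CC(Q)$ over the geometric generic point of $\bbP_A$. It is effective. Moving the zero section to a general constant section shows that its degree is $\chi(A,Q)$.

\subsection{Convolution}\label{sec:conv}

Let $\sigma\colon A\times A\to A$ be the sum and $Q_1*Q_2=R\sigma_*(Q_1\boxtimes Q_2)$. We work modulo perverse sheaves of Euler characteristic zero. In case (b), the Tannaka category $\langle P\rangle$ and the identity
\begin{equation}\label{eq:mult}
\cc(Q_1*Q_2)=\cc(Q_1)\cdot\cc(Q_2)\quad\text{in the group ring }\bbZ[A(\bar F)]
\end{equation}
are provided by \cite{KW,Kr21}; see \cite[sect.~3.1, 5.3]{JKLM}.

For case (a), let $Q_1,Q_2$ have finite Gauss maps. By (S3) and (S4), the cone $\SSu(Q_1*Q_2)$ lies in
\[
C=\{(a_1+a_2,\xi)\mid (a_i,\xi)\in\SSu(Q_i)\}.
\]
This set is finite over the locus $\xi\ne0$, so it has dimension at most $g$. Hence all constituents of $Q_1*Q_2$ have finite Gauss map, and (S4) gives \eqref{eq:mult}.

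Moreover, $Q_1*Q_2$ is perverse modulo lisse sheaves. Indeed, let $f$ be a local function with an isolated characteristic point for $C$ at $a$, with $df(a)\neq0$. Then $f\circ\sigma$ has only isolated characteristic points for $Q_1\boxtimes Q_2$ above $a$. So the vanishing cycles of $Q_1*Q_2$ at $a$ lie in the perverse degree. By (S2), the perverse cohomology sheaves in nonzero degrees therefore have singular support in the zero section. Convolution is rigid \cite{We} and all dimensions $\chi(A,Q)$ are nonnegative integers. So $\langle P\rangle$ is a Tannaka category by Deligne's criterion \cite{De}, and $G$ is reductive because $V$ is faithful and irreducible.

\subsection{Supports}

\begin{lemma}\label{lem:support}
Let $Q\in\langle P\rangle$ be simple with support $Y$. Suppose that $\dim Z_y\le g-2$ for all points $y$ of $\cc(Q)$.
\begin{enumerate}
\item The support $Y$ is one of the $Z_y$ and contains the others. The points with $Z_y=Y$ form the generic fiber of the conormal variety of $Y$.
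\item Suppose $\dim Y>0$, and let $Y'$ be a subvariety with $\dim Y+\dim Y'\le g$. Then the tangent spaces of $Y$ and $Y'$ at general points meet trivially. In particular $\dim(Y+Y')=\dim Y+\dim Y'$, and $Y$ generates $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every component of $\SSu(Q)$ other than the zero section dominates $\bbP_A$. This holds for dimension reasons in case (a), and by \cite[th.~2.8]{JKLM} in case (b). So $Q$ is lisse outside the $Z_y$. If $Y=A$, purity of the branch locus makes $Q$ lisse, hence of Euler characteristic zero. Thus $Y\neq A$, and the claim follows from (S1).

(2) In case (b), use \cite[lemma~2.7]{JKLM} and generic smoothness. In case (a), let $T'$ be the tangent space at a smooth point of $Y'$, and suppose that it meets the general tangent space of $Y$ nontrivially. Then the preimage of $\bbP(T'^\perp)$ in the conormal variety of $Y$ has dimension at least
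\[
\dim Y+(g-\dim Y-\dim T')>\dim\bbP(T'^\perp),
\]
which contradicts finiteness. Finally, if $Y$ lay in a coset of an abelian subvariety $B\ne A$, we would get a contradiction from a subvariety $Y'\subset B$ of dimension $\dim B-\dim Y+1$.
\end{proof}

The following extends part of \cite[prop.~3.3]{JKLM} to our setting.

\begin{lemma}
It suffices to prove theorems \ref{A}--\ref{D} when $G$ is connected.
\end{lemma}

\begin{proof}
Let $Q$ correspond to an irreducible representation of $G/G^\circ$. Its convolution powers have finitely many simple constituents, so by \eqref{eq:mult} the points of $\cc(Q)$ are torsion. By lemma~\ref{lem:support}, $Q$ is a skyscraper sheaf $\delta_a$. The points $a$ that arise form a finite group $\Gamma$. Let $\varphi\colon A\to A/\Gamma$ be the \'etale quotient.

Since $P$ is nondivisible, $\varphi_*P$ is simple. Its Tannaka group is a reductive subgroup of $G$. The formula $\Hom(\delta_0,\varphi_*Q')=\bigoplus_{a\in\Gamma}\Hom(\delta_a,Q')$ shows that this subgroup has the same invariants as $G^\circ$ in every representation, so it equals $G^\circ$. Assumption~\ref{ass}, the dimension of the support and its reduced Gauss degree are unchanged. If $\varphi(X)=Z+Z'$, then $X$ is a sum of components of $\varphi^{-1}(Z)$ and $\varphi^{-1}(Z')$.
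\end{proof}

We assume from now on that $G$ is connected.

\section{From weights to subvarieties}\label{sec:weights}

In this section we attach a subvariety to each weight, study sums of these subvarieties, and prove theorem~\ref{A}.

\subsection{The weight map}

Let $\sfX$ be the character group of a maximal torus of $G$, and let $W$ be the Weyl group.

\begin{proposition}
There is a homomorphism $x\colon\sfX\to\sfA$ such that
\[
\cc(U)=\sum_\mu\,[x(\mu)]\quad\text{in }\bbZ[\sfA]
\]
for every representation $U$ of $G$, where $\mu$ runs over the weights of $U$ with multiplicity. For every $\tau\in\Aut(\bar F/F)$ there is $w\in W$ with $\tau\circ x=x\circ w$.
\end{proposition}

\begin{proof}
By \eqref{eq:mult}, $\cc$ is a ring homomorphism $\bbZ[\sfX]^W\to\bbZ[L]$ for a lattice $L\subset\sfA$. Let $S$ and $T$ be the complex tori with character groups $L$ and $\sfX$. We obtain a morphism $S\to T/W$. Choose an irreducible component $S'\subset S\times_{T/W}T$ that is finite and surjective over $S$.

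Let $(s,t)\in S'$ with $s$ torsion. Since $\cc(U)$ is effective of degree $\dim U$, we have $|\mathrm{tr}(t\mid U)|\le\dim U$ for all $U$. Applied to the symmetric powers of $V$, this shows that the eigenvalues of $t$ on $V$ have absolute value at most one. They are nonzero algebraic integers, and the same bound applies to their conjugates. By Kronecker's theorem $t$ is torsion.

So torsion points are dense in $S'$, which is therefore a translate of a subtorus \cite{La}. The only point above $s=1$ is $(1,1)$. Hence $S'$ is a torus isogenous to $S$, and $S'\to T$ gives the required map $x\colon\sfX\to L\otimes\bbQ$.

The cycles $\cc(U)$ are Galois invariant, so $\tau\circ x$ has the same property as $x$. Two homomorphisms from a torus to $T$ that agree in $T/W$ differ by an element of $W$.
\end{proof}

The map $x$ kills the characters of $G$, since their images are Galois invariant. So we view it as a linear map on the rational weight space $\sfX_\bbQ$ of $G^*$. Let $M\subset W$ be the group of all $w$ such that $x\circ w$ is a Galois conjugate of $x$. For $\mu\in\sfX_\bbQ$ put
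\[
Z_\mu:=Z_{x(\mu)},\qquad r(\mu):=\dim Z_\mu\le g-1.
\]
These depend only on the $M$-orbit of $\mu$, and $r$ is unchanged by nonzero scalars. By lemma~\ref{lem:support}, we have $r(\mu)\le d$ for all weights $\mu$ of $V$, and $Z_\mu=X$ for at least one of them. In particular $G^*\ne1$.

\subsection{An averaging formula}

Choose a finite normal extension $F'/F$ over which a lattice spanning $x(\sfX_\bbQ)$ is defined. Choose a normal projective model $B\to\bbP_A$ of $F'$ on which the points of this lattice become morphisms $y\colon B\to A$. In case (a) we take the normalization of $\bbP_A$ in $F'$. This is possible because the points of $A(\bar F)$ whose closure in $A\times\bbP_A$ is finite over $\bbP_A$ form a subgroup closed under division.

Let $h$ be the pullback to $B$ of the hyperplane class, and let $\Theta$ be an ample real divisor class on $A$. For $0\le i\le g-1$ put
\[
p_i(y):=\frac{(y^*\Theta)^i\cdot h^{g-1-i}}{[F':F]},\qquad
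s_i(y):=\frac{y_*(h^{g-1-i})}{[F':F]},
\]
where cycles are taken modulo numerical equivalence. By the theorem of the cube, $p_i$ extends to a homogeneous polynomial of degree $2i$ on $x(\sfX_\bbQ)$. It is nonnegative, and $p_i(y)>0$ if and only if $\dim Z_y\ge i$. The Segre class $s_i(y)$ is effective or zero, and $s_i(ay)=a^{2i}s_i(y)$. We write $*$ for the Pontryagin product. The following is a version of \cite[lemma~3.3.1]{Kr21}.

\begin{proposition}\label{prop:average}
Let $y_1,\dots,y_t\in x(\sfX_\bbQ)$, and let $\tau_1,\dots,\tau_t$ be independent uniformly distributed elements of $\Aut(F'/F)$. For $i\le g-1$,
\[
\bbE\,p_i(\tau_1y_1+\dots+\tau_ty_t)=\sum_{b_1+\dots+b_t=i}\Theta^i\cdot\bigl(s_{b_1}(y_1)*\dots*s_{b_t}(y_t)\bigr).
\]
Both sides are positive if and only if $\dim(Z_{y_1}+\dots+Z_{y_t})\ge i$.
\end{proposition}

\begin{proof}
We may assume that the $y_l$ are morphisms on $B$. Let $y\colon B^t\to A$ be their sum, and let $h_l$ be the pullback of $h$ from the $l$-th factor.

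In case (a), the morphism $B^t\to\bbP_A^t$ is finite, and flat over the generic point of the small diagonal $\Delta$. So every component of the preimage of $\Delta$ dominates $\Delta$. The pullback of the cycle $\Delta$ is therefore $[F':F]^{t-1}$ times the average of the cycles $(\tau_1,\dots,\tau_t)_*[B]$. An $i$-dimensional linear subspace of $\Delta$ has class $\sum_{b_1+\dots+b_t=i}\prod_lh_l^{g-1-b_l}$. Intersecting with $(y^*\Theta)^i$ gives the formula.

In case (b), the closure of each $y_l$ in $A\times\bbP_A$ is a conormal variety, since convolution and isogenies preserve conormal cycles. The formula says that the total Segre class is multiplicative for the convolution of such cycles in degrees at most $g-1$. Conormal cycles correspond to constructible functions. As $T^*A$ is trivial, the Segre class in degree $b$ is $(-1)^b$ times the MacPherson class \cite{Ke}. The latter commutes with proper direct images \cite{Ma} and with external products \cite{Kw}. Since $A$ is simple, the only conormal variety invisible in the generic fiber is the zero section. It contributes only in degree $g$, so the formula follows from \eqref{eq:mult}.

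Finally, the terms on the right are nonnegative. Up to positive factors they are the terms in the expansion of $(y^*\Theta)^i\cdot(h_1+\dots+h_t)^{t(g-1)-i}$. Since $\sum h_l$ is nef and big, this number is positive exactly when $\dim y(B^t)\ge i$.
\end{proof}

\begin{corollary}\label{cor:sum}
Let $\mu_1,\dots,\mu_t\in\sfX_\bbQ$ and $Y=Z_{\mu_1}+\dots+Z_{\mu_t}$.
\begin{enumerate}
\item There are $w_l\in M$, with $w_1=1$, such that $\mu=\sum w_l\mu_l$ satisfies
\[ r(\mu)=\min\{\dim Y,g-1\}. \]
If $Y\ne A$, then $Z_\mu=Y$.
\item The number $\min\{\dim Y,g-1\}$ does not change if the $\mu_l$ are multiplied by arbitrary nonzero rational numbers.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from the proposition and the inclusion $Z_\mu\subset Y$. For (2), note that scaling multiplies each term on the right-hand side by a positive number.
\end{proof}

\subsection{Proof of theorem~\ref{A}}

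Suppose that $V=V_1\boxtimes V_2$ for a nontrivial decomposition of $\Lie G^*$. Choose weights $\mu_i$ of $V_i$ with $Z_{\mu_1+\mu_2}=X$. All the $\mu_1+w\mu_2$ are weights of $V$. Since $d\le g-2$, corollary~\ref{cor:sum} gives $X=Z_{\mu_1}+Z_{\mu_2}$.

It remains to see that neither summand is a point. Suppose $Z_{\mu_2}$ is one, so that $Z_{\mu_1}=X$. Some weight $\mu_2'$ of $V_2$ has $x(\mu'_2)\ne0$; otherwise, by lemma~\ref{lem:support}(1), the adjoint representation of a simple factor would be a skyscraper sheaf, hence of dimension one. Then $\dim(X+Z_{\mu_2'})>d$ by lemma~\ref{lem:support}(2). Corollary~\ref{cor:sum} now produces a weight of $V$ with $r>d$, a contradiction. \qed

\section{Exceptional groups and spin representations}

In this section we prove theorem~\ref{B}. So let $G^*$ be simple and $2d<g-1$.

\subsection{Independent pairs}

Among the dominant weights of $V$ that are nonzero on $G^*$ there is a smallest one. It is either minuscule or the highest short root. Let $U$ be the irreducible representation of $G$ with this highest weight. Its weights are weights of $V$, and $\dim U>1$. By lemma~\ref{lem:support}, the support $Y$ of the corresponding perverse sheaf has dimension $e$ with $0<e\le d$.

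Call a pair $(\mu,\nu)$ of weights of $U$ \emph{independent} if the field $k(x(\mu),x(\nu))$ has transcendence degree $2e$ over $k$. The \emph{hull} of such a pair is the subspace
\[
H:=\{\eta\in\sfX_\bbQ\mid x(\eta)\text{ is algebraic over }k(x(\mu),x(\nu))\}.
\]
We have $r\le2e$ on $H$, and any $\eta\in H$ with $r(\eta)=2e$ determines $H$.

\begin{lemma}\label{lem:pairs}
Independent pairs exist, and their images in $\sfA^2$ form a single Galois orbit. For an independent pair $(\mu,\nu)$ with hull $H$, the following hold.
\begin{enumerate}
\item We have $Z_{\mu\pm\nu}=Y\pm Y$ and $r(\mu\pm\nu)=2e$. In particular $\mu\pm\nu$ is not a multiple of a weight of $U$.
\item Let $\mu',\nu'$ be weights of $U$ with $\mu'+\nu'=\mu+\nu$ or $\mu'-\nu'=\mu-\nu$. Then $(\mu',\nu')$ is independent with hull $H$.
\item The $M$-orbit of $\mu+\nu$ is not contained in $H$. In particular $H\ne\sfX_\bbQ$.
\end{enumerate}
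\end{lemma}

\begin{proof}
By lemma~\ref{lem:support}, $\dim(Y\pm Y)=2e$. So existence follows from corollary~\ref{cor:sum}. An independent pair is represented by a generic point $(y,y')$ of $Y\times Y$, which gives (1).

The generic point $\xi$ of $\bbP_A$ is conormal to $Y$ at $y$ and $y'$. So it lies in the linear space $\bbP((T_yY+T_{y'}Y)^\perp)$, which has dimension $g-1-2e$. Counting transcendence degrees shows that $\xi$ is generic in this space over $k(y,y')$. Thus $(y,y',\xi)$ is a generic point of an irreducible variety that does not depend on the pair. This proves the claim about the Galois orbit.

In (2), the field $k(x(\mu'),x(\nu'))$ has transcendence degree at most $2e$. It contains $k(x(\mu+\nu))$ or $k(x(\mu-\nu))$, so it is algebraic over that field by (1).

For (3), note that $Y+Y$ generates $A$. By corollary~\ref{cor:sum}, some sum of $M$-conjugates of $\mu+\nu$ has $r=g-1>2e$.
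\end{proof}

Fix an independent pair $(\mu,\nu)$ with hull $H$. To prove theorem~\ref{B}, we must exclude the exceptional groups, and the case where $U$ is a spin representation in type $B_n$ with $n\ge3$ or $D_n$ with $n\ge5$.

\subsection{Spin representations}

Here $\mu$ and $\nu$ have coordinates $\pm\frac12$. Let $I$ be the set of indices where they agree and $J$ its complement. Changing the sign of a coordinate in both vectors preserves their difference if the index is in $I$, and their sum if it is in $J$. In type $B_n$, lemma~\ref{lem:pairs}(2) gives $\eps_j\in H$ for all $j$, which contradicts (3).

In type $D_n$ we may change two signs within $I$ or two within $J$, and we also have $\mu\pm\nu\in H$. Hence $\eps_j\in H$ for all $j\in I$ unless $|I|=2$, and likewise for $J$. So exactly one of the two sets has two elements. If it is $I$, then $n$ is even and we replace $\nu$ by $-\nu$. We may thus assume that $J=\{1,2\}$, and that $H$ is spanned by the root $\alpha=\mu-\nu$ and by $\eps_3,\dots,\eps_n$.

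By lemma~\ref{lem:pairs}(3), some $\eps_j$ with $j\ge3$ has an $M$-conjugate outside $H$, say $\pm\eps_1$. Hence $0<r(\eps_1)\le2e$. Lemma~\ref{lem:support}(2), applied twice, gives $\dim(Z_\alpha+Z_{\eps_1})>2e$. So $r(\alpha+w\eps_1)>2e$ for some $w\in M$. This vector is not in $H$, so it is a combination of $\eps_1$ and $\eps_2$.

By corollary~\ref{cor:sum}(2) we get $\dim(Z_{\eps_1}+Z_{\eps_2})>2e$. Hence $r(\eps_1+w'\eps_2)>2e$ for some $w'\in M$. But $\eps_1+w'\eps_2$ is zero, or $2\eps_1$, or a root. Roots are differences of two weights of $U$, so $r\le 2e$ in all three cases, a contradiction.

\subsection{Exceptional groups}

Suppose first that $U$ is minuscule, of type $E_6$ or $E_7$. For two distinct weights in type $E_6$, either the difference is a root or the sum is the negative of a weight. For two nonproportional weights in type $E_7$, the sum or the difference is a root. By lemma~\ref{lem:pairs}(1), after replacing $\nu$ by $-\nu$ in type $E_7$ if necessary, $\alpha=\mu-\nu$ is a root.

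Then $H$ contains all weights $\mu'$ with $\langle\mu',\alpha^\vee\rangle=1$. Their projections to $\alpha^\perp$ are the weights of a six-dimensional representation of $A_5$, respectively the twelve-dimensional representation of $D_6$. So $H=\sfX_\bbQ$, a contradiction.

\medskip

In the remaining cases the nonzero weights of $U$ are the short roots. By lemma~\ref{lem:pairs}(1), $\mu$ and $\nu$ are orthogonal. This is impossible in type $G_2$. In type $F_4$ we may take $(\mu,\nu)=(\eps_1,\eps_2)$. Then $H$ contains all the vectors $\frac12(1,1,\pm1,\pm1)$, so again $H=\sfX_\bbQ$.

In types $E_6$, $E_7$, $E_8$ the Weyl group is transitive on orthogonal pairs of roots. So we may take $(\mu,\nu)=(\eps_1+\eps_2,\eps_1-\eps_2)$ in a subsystem $D_m$, with $m=5,6,8$ respectively. Repeated use of lemma~\ref{lem:pairs}(2) shows that all the pairs $(\eps_i+\eps_j,\eps_i-\eps_j)$ are independent with hull $H$. This excludes $E_8$. For $E_6$ and $E_7$ it shows that $H$ is the hyperplane spanned by $D_m$.

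The stabilizer $M_H\subset M$ of $H$ acts on it by signed permutations, and the points $x(\pm\eps_j)$ are pairwise distinct. Since independent pairs form one Galois orbit, $M_H$ is transitive on the ordered pairs $(\pm\eps_i,\pm\eps_j)$ with $i\neq j$. It follows that
\begin{equation}\label{eq:noline}
M_H\text{ preserves no line in }H.
\end{equation}
Indeed, a generator $v$ of such a line would satisfy $v_i^2=v_j^2$ and $v_iv_j=-v_iv_j$ for all $i\ne j$.

Let $u$ be a normal vector of $H$, chosen to be a minuscule weight for $E_6$ and a root for $E_7$. Normalize roots to have square length two. A $W$-conjugate $u'\ne\pm u$ is of one of two kinds:
\begin{itemize}
\item $(u,u')=-\frac23$ for $E_6$, respectively $(u,u')=0$ for $E_7$. Then $u'$ is orthogonal to some $\eps_j$.
\item $(u,u')=\frac13$ for $E_6$, respectively $(u,u')=\pm1$ for $E_7$. Then $u'$ projects to a half-spin weight in $H$.
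\end{itemize}
Each $\eps_j$ has $r(\eps_j)=2e$ and so determines $H$. Therefore the normals of two distinct $M$-conjugates of $H$ are never in the first relative position.

Take the normals $u'$ of the $M$-conjugates $H'\ne H$, with signs chosen so that $(u,u')>0$. Let $\Sigma\subset H$ be the set of their projections. It is nonempty by lemma~\ref{lem:pairs}(3) and consists of weights of one half-spin representation. Each element of $M_H$ maps it to $\pm\Sigma$. No two of its elements differ in exactly four coordinates, since their normals would then be in the first position.

So either $m=6$ and $\Sigma=\{v,-v\}$, or any two distinct elements of $\Sigma$ differ in two coordinates. In the second case their scalar products equal $m/4-1>0$, so the sum of the elements of $\Sigma$ is nonzero. Both cases contradict \eqref{eq:noline}. This proves theorem~\ref{B}. \qed

\section{Tensor representations}

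\subsection{The length of a weight}

Let $G^*$ be of type $A_{n-1}$, $B_n$, $C_n$ or $D_n$, and let $V$ be a tensor representation with highest weight $\lambda$. Its \emph{length} $L$ is the least number of terms needed to write $\lambda$ as a sum of vectors $\pm\eps_j$. Length one means that $V$ is the standard representation or its dual. A \emph{$t$-vector} is a vector with $t$ coordinates equal to $\pm1$ and the others zero.

\begin{lemma}\label{lem:length}
Every weight of $V$ is a sum of at most $L$ vectors $\pm\eps_j$. Moreover:
\begin{enumerate}
\item In types $B$, $C$, $D$, let $t\le L$, with $t\le n-2$ in type $D$. Then the difference of two $t$-vectors is a weight of $V\otimes V^\vee$. If $t\equiv L\bmod2$, every $t$-vector is a weight of $V$.
\item In type $A$, write $\lambda$ with integer coordinates, the positive ones adding up to $a$ and the negative ones to $-b$. For $j\ge 0$, every vector with $a-j$ entries $1$, with $b-j$ entries $-1$ and zeros elsewhere is a weight of $V$. For $t\le L$, every $2t$-vector with coordinate sum zero is a weight of $V\otimes V^\vee$.
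\end{enumerate}
\end{lemma}

\begin{proof}
The weights of $V$ are the points of the convex hull of $W\lambda$ that are congruent to $\lambda$ modulo roots. The same holds for $V\otimes V^\vee$ with $\lambda-w_0\lambda$ in place of $\lambda$. The claims follow by comparing partial sums of coordinates. For the last one, use the formula $L=\sum_{j\le n/2}(\lambda_j-\lambda_{n+1-j})$, whose terms are nonincreasing nonnegative integers.
\end{proof}

\subsection{Proof of theorem~\ref{C}}

Put $Z_j=Z_{\eps_j}$. A \emph{$t$-fold sum} is a subvariety $Z_{j_1}+\dots+Z_{j_t}$, with repetitions allowed. Let $m_t$ be the maximum of $\min\{\dim Y,g-1\}$ over all $t$-fold sums $Y$. By corollary~\ref{cor:sum}(2), inserting signs does not change $m_t$, and
\begin{equation}\label{eq:mt}
r(\mu)\le m_t\quad\text{if $\mu$ has at most $t$ nonzero coordinates.}
\end{equation}

Since $X$ generates $A$, the $Z_j$ together generate $A$. So every subvariety $Y\neq A$ satisfies $\dim(Y+Z_j)>\dim Y$ for some $j$. Thus $m_t<g-1$ implies $m_{t+1}>m_t$. By corollary~\ref{cor:sum}(1) and \eqref{eq:mt}, it also implies $t<n$.

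We show by induction that $m_{2s}\le2d$ for $0\le s\le L$. Let $s\ge1$ and assume $m_{2s-2}\le2d<g-1$. Then $2s-1\le n$, so $s\le n-2$ in type $D$. Also no $s$-fold sum equals $A$: this is clear for $s=1$, and $m_s\le m_{2s-2}$ for $s\ge2$.

Choose $s$-fold sums $Y'$, $Y''$ with $\min\{\dim(Y'-Y''),g-1\}=m_{2s}$, and with $\dim Y'+\dim Y''$ maximal subject to this. Then omitting any summand from $Y'$ or $Y''$ lowers its dimension. Otherwise we could exchange that summand for one that enlarges the sum.

By corollary~\ref{cor:sum}(1) we have $Y'=Z_\mu$, where $\mu$ is a sum of $M$-conjugates of the $s$ vectors $\eps_j$ defining $Y'$. If two of these conjugates had the same index, corollary~\ref{cor:sum}(2) would allow us to omit a summand without lowering the dimension. So $\mu$ is an $s$-vector, with positive entries in type $A$. In the same way $Y''=Z_\nu$.

Now $r(\mu-w\nu)=m_{2s}$ for some $w\in M$. By lemma~\ref{lem:length}, the vector $\mu-w\nu$ is a difference of two weights of $V$. Hence $m_{2s}\le2d$, which completes the induction.

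In particular $2L<n$ and $m_1<\dots<m_L<g-1$. By corollary~\ref{cor:sum} and \eqref{eq:mt}, the value $m_L$ of $r$ is attained by an $L$-vector, and in type $A$ we can prescribe how many of its entries are positive. So it is attained by a weight of $V$, and $m_L\le d$.

On the other hand, $X$ lies in a sum of at most $L$ subvarieties $\pm Z_j$, and this sum has dimension at most $m_L$. Hence $X$ equals the sum and $d=m_L$. As $L\ge2$ we have $d>m_1$, so at least two summands have positive dimension. \qed

\section{Supports of large Gauss degree}

We now prove theorem~\ref{D}. All implied constants in this section depend only on~$g$.

\subsection{Reduction to a single orbit}

Choose a weight $\mu$ of $V$ with $Z_\mu=X$. The reduced Gauss degree of $X$ is the number of Galois conjugates of $x(\mu)$, so it is at most $|W|$. We may therefore assume that $G^*$ is classical, with coordinates $\eps_1,\dots,\eps_n$ and $n>2g$.

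Let $\widetilde W$ be the group of permutations in type $A$ and the group of all signed permutations otherwise. Let $\Omega$ be the union of the $\widetilde W$-orbits of the weights of $V$. Then $r\le d$ on $\Omega$. Only type $D$ needs comment. There the nonnegative polynomial $p_{d+1}\circ x$ has degree less than $n$, so its averages over $W$ and $\widetilde W$ agree.

The group $M$ permutes the indices $1,\dots,n$. For an orbit $O$ and a vector $\nu$, put $\nu_O=\sum_{j\in O}\nu_j\eps_j$. In type $A$ this is defined modulo $\sum_{j\in O}\eps_j$, which is $M$-invariant and so killed by $x$. For $\nu\in\Omega$ and any $w_O\in M$, the vector $\sum_Ow_O\nu_O$ lies in $\Omega$. Corollary~\ref{cor:sum} gives $\dim\sum_OZ_{\nu_O}\le d$. In particular
\begin{equation}\label{eq:orbit}
r(\nu_O)\le d\quad\text{for all }\nu\in\Omega,
\end{equation}
and $X=\sum_OZ_{\mu_O}$.

Since $X$ is not a sum, there is an orbit $O$ with $x(\mu)=x(\mu_O)$. Fix it and put $m=|O|$. The reduced Gauss degree is at most $2^mm!$, so we may assume that $m$ is as large as we wish. Up to sign, the subvariety $Z=Z_{\eps_j}$ is the same for all $j\in O$. It generates $A$ because $X$ does. Let $W_O\subset\widetilde W$ be the subgroup acting only on the coordinates in $O$.

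\subsection{Sampling without replacement}

Let $d_t$ be the minimum of $g-1$ and the dimension of the sum of $t$ copies of $Z$. We write $\|\cdot\|$ for the Euclidean norm.

\begin{proposition}\label{prop:sampling}
Let $m$ be large in terms of $g$, and let $\nu\in\bbQ^O$.
\begin{enumerate}
\item If $\nu$ is a $t$-vector with $t\le g-1$, then $r(w\nu)\ge d_t$ for some $w\in W_O$.
\item Suppose that $|\sum_j\nu_j|\le g\|\nu\|$. Suppose also that, for some $t\ge g-1$, we have $\|\nu\|^2\le t$ and at least $t$ coordinates satisfy $|\nu_j|\ge\frac12$. Then $r(w\nu)=g-1$ for some $w\in W_O$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J_1,J_2,\dots$ be independent and uniformly distributed on the $W_O$-orbit of some $\eps_j$ with $j\in O$. Their law is $M$-invariant, and the classes $s_b=s_b(x(\pm\eps_j))$ depend neither on $j\in O$ nor on the sign. Fix $i\le g-1$ and put $q=p_i\circ x$. Proposition~\ref{prop:average} gives
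\begin{equation}\label{eq:iid}
\Phi(a):=\bbE\,q\Bigl(\sum_la_lJ_l\Bigr)=\sum_{\sum b_l=i}\pi_b\prod_la_l^{2b_l},
\end{equation}
where $\pi_b=\Theta^i\cdot(s_{b_1}*s_{b_2}*\cdots)\ge0$.

(1) Take $i=d_t$, and let $a\in\{\pm1\}^t$ list the nonzero entries of $\nu$. Then $\Phi(a)>0$. The event that $J_1$ and $J_2$ have the same index has probability $1/m$. Conditionally on it, the expectation is an average of values $\Phi(a_1\pm a_2,0,a_3,\dots)$. By \eqref{eq:iid} these are at most $4^i\Phi(a)$. So for $m>4^i\binom t2$, some tuple with distinct indices contributes positively to $\Phi(a)$.

(2) Take $i=g-1$. We first adapt $\Theta$ to $Z$. The curve class $s_1$ is positive on every nonzero nef real class $D$. Indeed, let $y\colon B\to A$ represent a multiple of $x(\eps_j)$. If $D\cdot s_1=0$, then $y^*D\equiv0$ because $h$ is nef and big. For any $u\ge1$ and the sum map $\sigma\colon A^u\to A$, the class
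\begin{equation}\label{eq:nef}
u\sum_l\mathrm{pr}_l^*D-\sigma^*D\equiv\sum_{l<l'}(\mathrm{pr}_l-\mathrm{pr}_{l'})^*D
\end{equation}
is nef. Since $Z$ generates $A$, it follows that $D\equiv0$.

So the nef classes $D$ with $D\cdot s_1=1$ form a compact set. Let $\Theta$ maximize $D^g$ on it. Then $\Theta$ is ample, and differentiating gives $s_1\equiv\Theta^{g-1}/\Theta^g$. Poincar\'e's formula \cite{Bea} yields
\[
\kappa:=\Theta^i\cdot s_1^{*i}=\frac{i!\,g!}{g^i\,(g-i)!}>0.
\]
The Khovanskii--Teissier inequalities on $B$ \cite[\S1.6]{Laz} give $\Theta^b\cdot s_b\le(\Theta\cdot s_1)^b=1$. By \eqref{eq:nef} with $u\le i$, all the $\pi_b$ are therefore $O(1)$.

Keeping only the terms of \eqref{eq:iid} with all $b_l\le1$, we get
\begin{equation}\label{eq:lower}
\Phi(\nu)\ge\kappa\binom ti4^{-i}\ge\kappa\,(4i)^{-i}\,\|\nu\|^{2i}.
\end{equation}
We compare this with the average $\Phi'(\nu)$ of $q(w\nu)$ over $w\in W_O$. That average is the same expectation, conditioned on the $J_l$ having distinct indices.

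Let $\tilde q$ be the symmetric $2i$-linear form polarizing $q$. For a partition $\rho$ of $\{1,\dots,2i\}$, evaluate $\tilde q$ with one variable $J_l$ in all the slots of each block. Let $c_\rho$ be the expectation when the variables of different blocks are independent, and $c'_\rho$ the expectation when they are conditioned to have distinct indices. Then
\[
\Phi(\nu)=\sum_\rho c_\rho\,S_\rho(\nu),\qquad\Phi'(\nu)=\sum_\rho c'_\rho\,S_\rho(\nu).
\]
Here $S_\rho(\nu)$ is the sum of $\prod_{\beta\in\rho}\nu_{j(\beta)}^{|\beta|}$ over all injective maps $j\colon\rho\to O$.

Each $c_\rho$ is a coefficient of \eqref{eq:iid} divided by a multinomial coefficient, so $c_\rho=O(1)$. Conditioning some blocks to share an index gives an average of numbers $\pm c_{\rho'}$ for a coarser partition $\rho'$, and such an event has probability at most $1/m$. By inclusion and exclusion, $c'_\rho=c_\rho+O(1/m)$.

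Moreover $S_\rho$ is a universal polynomial in the power sums of the $\nu_j$. The bound on $\sum\nu_j$ therefore gives $S_\rho(\nu)=O(\|\nu\|^{2i})$. Thus
\[
\Phi'(\nu)=\Phi(\nu)+O(\|\nu\|^{2i}/m),
\]
which is positive for large $m$ by \eqref{eq:lower}.
\end{proof}

\subsection{Proof of theorem~\ref{D}}

By \eqref{eq:orbit}, no element of $\Omega$ has an $O$-component that satisfies the conditions of proposition~\ref{prop:sampling}(2). This rules out the following cases.
\begin{itemize}
\item The highest weight has half-integral coordinates. Then $\Omega$ contains all vectors with entries $\pm\frac12$. Balance the signs on $O$ and take $t=m$.
\item The type is $B$, $C$ or $D$, and $V$ is a tensor representation of length $L\ge g$. By lemma~\ref{lem:length}, a $t$-vector supported on $O$ is a weight for $t=g-1$ or $t=g$.
\item The type is $A$ and $L\ge g$. Up to duality, we may normalize the coordinates of $\lambda$ to have sum $c$ with $0\le c\le n/2$. If $c<g-1$, lemma~\ref{lem:length} again provides a $t$-vector on $O$ with $t\in\{g-1,g\}$. If $c\ge g-1$, all weights of the $c$-th wedge power occur in $V$. One of them has exactly $t=\min\{c,\lfloor m/2\rfloor\}$ entries $1$ in $O$. After subtracting $\frac tm\sum_{j\in O}\eps_j$, its $O$-component satisfies the conditions.
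\end{itemize}
So $V$ is a tensor representation of length $L\le g-1$. By lemma~\ref{lem:length}, some $L$-vector supported on $O$ is a weight of $V$. Hence $d_L\le d<g-1$ by proposition~\ref{prop:sampling}(1).

On the other hand, $X=Z_{\mu_O}$ lies in a sum of at most $L$ copies of $\pm Z$. This sum has dimension at most $d_L$, so it equals $X$, and $d=d_L$. Since $X$ is not a sum, we get $X=\pm Z$ and $d_L=d_1$. As $Z$ generates $A$, this forces $L=1$. So $G$ is big. \qed

\end{document}
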